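\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{claim}{Claim}[theorem]
\newenvironment{subproof}{\begin{proof}[Proof of Claim]}{\end{proof}}
\newcounter{oq}
\newcommand{\que}{\refstepcounter{oq}\par\smallskip\noindent{\bf \theoq.}~}

\DeclareMathOperator{\Ld}{Ld}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\VC}{VC}
\DeclareMathOperator{\maj}{maj}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\supp}{supp}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\title{Trees and Ladders in Binary Relations:\\
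A Polynomial Upper Bound for the\\ Littlestone Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
View a binary relation $M$ as a zero-one matrix. Its threshold dimension
$\Th(M)$ is the length of a longest ladder (half graph) in $M$. Its
Littlestone dimension $\Ld(M)$, or Shelah's 2-rank, is the largest height of a
complete binary decision tree all of whose branches are realized by rows of
$M$. Hodges showed in 1981 that $\Ld(M)\le 2^{t+O(1)}$, where $t=\Th(M)$.
We prove that the exponential is unnecessary:
\[
\Ld(M)\le 144\,v\,t\log_2(2t)\le 144\,t^2\log_2(2t),
\]
where $v$ is the Vapnik--Chervonenkis dimension of $M$. For bounded $v$ this is
optimal up to the logarithmic factor.

The bound has two consequences.
\begin{itemize}\item
The largest dual Littlestone dimension of a relation with $\Ld(M)=d$ is
$2^{\Theta(d)}$. The classical upper bound is doubly exponential.
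\item
A graph of order $n$ without a half graph of order $k$ has a clique or an
independent set of size at least $\frac12 n^{1/O(k^2\log k)}$. The classical
exponent is exponentially small in $k$.
\end{itemize}
The proof rests on an entropy version of the greedy refinement of neighborhood
classes that Pikhurko, Veith, and Verbitsky used to bound the length of the
Ehrenfeucht game.
\end{abstract}

\tableofcontents

\section{Introduction}\label{s:intro}

A binary relation $M$ can be written as a zero-one matrix, in which a row $r$
has entry $r(c)$ in a column $c$. Examples are the adjacency relation of a
graph, a class of hypotheses evaluated on a set of points, and a formula
$\varphi(x,y)$ interpreted in a structure. A {\em ladder of length $t$\/} in $M$
consists of rows $r_0,\dots,r_t$ and columns $c_1,\dots,c_t$ such that
\[
r_i(c_j)=1\quad\text{iff}\quad j\le i.
\]
A {\em tree of height $h$\/} in $M$ consists of a column $c_\sigma$ for every
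binary word $\sigma$ of length less than $h$ and a row $r_x$ for every binary
word $x$ of length $h$ such that, for $b\in\{0,1\}$,
\[
r_x(c_\sigma)=b\quad\text{whenever $\sigma b$ is a prefix of $x$}.
\]
The {\em threshold dimension\/} $\Th(M)$ is the largest length of a ladder in
$M$, and the {\em Littlestone dimension\/} $\Ld(M)$ is the largest height of a
tree in $M$. By a theorem of Shelah \cite{She}, either both numbers are finite
or neither is. In the former case $M$ is called {\em stable}.

One half of this equivalence is quantitatively understood. Binary search
turns a ladder into a tree and gives $\Th(M)\le 2^{\Ld(M)+1}-2$, with equality
for a ladder of that length. Our subject is the other half. Let
\[
f(t)=\max\{\Ld(M):\Th(M)\le t\}.
\]
Simple examples give a linear lower bound for $f$ (see Examples \ref{ex:tree}
and \ref{ex:three}). The upper bound in general use is due to Hodges \cite{Hod}:
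\begin{equation}\label{eq:hodges}
f(t)\le 2^{t+O(1)}.
\end{equation}
To the best of our knowledge, it has remained open whether the exponential
in \eqref{eq:hodges} is necessary. We show that it is not. Let $\VC(M)$ denote
the Vapnik--Chervonenkis dimension of $M$, which never exceeds $\Th(M)$. All
logarithms are to the base 2.

\begin{theorem}\label{thm:main}
If $\Th(M)=t\ge1$ and $\VC(M)=v$, then
\[
\Ld(M)\le 144\,v\,t\log(2t).
\]
In particular, $f(t)\le144\,t^2\log(2t)$.
\end{theorem}

Thus every tree of height $h\ge2$ forces a ladder of length
$\Omega(\sqrt{h/\log h})$, whereas \eqref{eq:hodges} guarantees about $\log h$.
If $v$ is bounded, we get a ladder of length $\Omega(h/\log h)$, and there may
be none longer than $h$. We do not determine the exact order of $f$, which is
left between $t$ and $t^2\log t$.

The proof uses an idea from the work of Pikhurko, Veith, and Verbitsky on the
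first order definability of graphs \cite[Section 3.1]{PVV}. A set $X$ of
vertices divides the other vertices into classes according to their adjacency
to $X$. Those authors enlarge $X$ as long as the number of classes grows.
The process is short, because every step creates a class. When it stops the
classes are homogeneous, because otherwise one more step would be possible.
We run the same process on the columns of $M$, with the number of classes
replaced by the entropy of the partition. The resulting classes of rows are
almost homogeneous with respect to every column.

To see why this helps, split a tree at its root. Suppose for a moment that the
rows of each half agree with each other on all columns of the other half. Then
each half colors the columns of the other half with 0 and 1. A ladder of
color 1 on the left and a ladder of color 0 on the right can be joined, with
the root column between them. Ladders of the two remaining colors can be
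joined in the opposite order. Every column is available in exactly one of the
two options, so on average nothing is lost and half a step of the ladder is
gained. Greedy refinement produces this ideal situation, up to small errors, at
a price of $O(v\log t)$ levels of the tree.

Theorem \ref{thm:main} improves estimates that pass through
\eqref{eq:hodges}, and we give two instances. The {\em dual\/} Littlestone
dimension of $M$ is $\Ld(M^\top)$, where $M^\top$ is the transposed matrix. The
classical inequalities bound it by a double exponential in $\Ld(M)$ (see
\cite{Bha}). In fact a single exponential is the truth.

\begin{theorem}\label{thm:dual}
The maximum of $\Ld(M^\top)$ over all relations with $\Ld(M)=d$ is at least
$2^d$ and at most $576\,(d+2)\,4^d$.
\end{theorem}

A {\em half graph of order $k$\/} in a graph $G$ consists of $2k$ distinct
vertices $a_1,\dots,a_k$, $b_1,\dots,b_k$ such that $a_i$ and $b_j$ are adjacent
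iff $j\le i$. The other adjacencies are arbitrary. Malliaris and Shelah
\cite{MSh} proved that graphs without such a configuration have cliques or
independent sets of polynomial size. The exponent that comes from
\eqref{eq:hodges} is $2^{-O(k)}$. We obtain an exponent that is polynomial in
$1/k$.

\begin{theorem}\label{thm:eh}
Every graph of order $n$ without a half graph of order $k$ has a clique or an
independent set with at least $\frac12\,n^{1/(1296\,k^2\log(6k))}$ vertices.
\end{theorem}

\subsubsection*{Previous work}

The equivalence of long ladders and high trees is part of Shelah's Unstable
Formula Theorem \cite[Chapter II]{She}. The finite bounds of \cite{Hod} are also
presented in \cite[Section 6.7]{HodBook} and, in the language of learning
theory, in \cite{ALMM}. In the standard proof of \eqref{eq:hodges}, one row
colors the nodes of the tree and a monochromatic subtree is kept. Each step of
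the ladder may therefore cost half of the height.

Littlestone \cite{Lit} proved that $\Ld(M)$ is the optimal number of mistakes
in deterministic online learning of an unknown row of $M$. The connection with
Shelah's rank was pointed out by Chase and Freitag \cite{CFr}. In these terms,
Theorem \ref{thm:main} says that a class of threshold dimension $t$ can be
learned with $O(t^2\log t)$ mistakes. The bound \eqref{eq:hodges} enters the
lower bound for private learning in \cite{ALMM} and the regularity lemma for
stable graphs in \cite{MSh}. The existence of a polynomially large clique or
independent set was reproved for stable graphs by Chernikov and Starchenko
\cite{CSt}, and extended to graphs of bounded VC dimension by Nguyen, Scott, and
Seymour \cite{NSS}.

Our tools have several precedents besides \cite{PVV}. Conditioning on a few
variables until no further variable carries much information is familiar from
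correlation rounding \cite{RTa}. The partition obtained in Section
\ref{ss:max} is a one-sided form of the regularity lemma for bounded VC
dimension \cite{AFN,LSz}. The weights in Section \ref{ss:weights} are related to
the expected depth of a random branch, which defines the randomized Littlestone
dimension of Filmus, Hanneke, Mehalel, and Moran \cite{FHMM}. The new step is
Lemma \ref{lem:key}, which joins two ladders instead of extending one.

\subsubsection*{Organization of the paper}

Definitions, standard facts, and examples are collected in Section
\ref{s:prel}. Theorem \ref{thm:main} is proved in Section \ref{s:main}, where it
reappears as Theorem \ref{thm:main1}. Sections \ref{s:dual} and \ref{s:eh}
derive Theorems \ref{thm:dual} and \ref{thm:eh}. We close with open questions in
Section \ref{s:open}.

\section{Preliminaries}\label{s:prel}

\subsection{Relations}

The sets of rows and columns of a relation are nonempty and may be infinite. A
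single row is a ladder of length 0 and a tree of height 0. The rows of a ladder
are necessarily distinct, and so are its columns and the rows of a tree. The
columns of a tree may repeat.

A set $X$ of columns is {\em shattered\/} if every function $X\to\{0,1\}$ is the
restriction of a row. The largest size of a shattered set is $\VC(M)$. The
following facts are standard, the last one being due to Assouad \cite{Ass}.

\begin{proposition}\label{prop:basic}
Let $M$ be a stable relation.
\begin{enumerate}
\item $\VC(M)\le\Th(M)$ and $\VC(M)\le\Ld(M)$.
\item $\Th(M)\le2^{\Ld(M)+1}-2$.
\item $\Th(M^\top)\le\Th(M)+1$.
\item $\VC(M^\top)<2^{\VC(M)+1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
1) Shattered columns $c_1,\dots,c_v$ are the columns of a ladder. They also form
a tree in which $c_j$ is placed at all words of length $j-1$.

2) Take a ladder with $2^h$ rows and read words of length $h$ as binary
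numbers. Assign the row with number $x$ to a word $x$ of length $h$, and the
column with number $\sigma10\ldots0$ to a shorter word $\sigma$. This is a tree
of height $h$.

3) A ladder of length $t\ge1$ in $M^\top$ consists of columns $c_0,\dots,c_t$
and rows $r_1,\dots,r_t$ of $M$ with $r_j(c_i)=1$ iff $j\le i$. Then
$r_t,\dots,r_1$ and $c_{t-1},\dots,c_1$ form a ladder of length $t-1$ in $M$.

4) Suppose that $2^m$ rows of $M$ are shattered in $M^\top$, and index them by
the subsets of $\{1,\dots,m\}$. For each $j\le m$ there is a column that equals
1 on exactly those of these rows whose index contains $j$. These $m$ columns
are shattered in $M$.
\end{proof}

\begin{proposition}[Sauer \cite{Sau}, Shelah \cite{She72}]\label{prop:sauer}
If $\VC(M)\le v$, then the rows of $M$ have at most
$\sum_{i\le v}\binom si\le(s+1)^v$ distinct restrictions to any set of $s$
columns.
\end{proposition}

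Ladders will be joined as follows.

\begin{lemma}\label{lem:join}
Let $A$ and $B$ be ladders of lengths $a$ and $b$, let $c^*$ be a column, and
let $\delta\in\{0,1\}$. Suppose that
\begin{itemize}
\item
every row of $A$ has value $0$ at $c^*$ and value $1-\delta$ at all columns of
$B$;
\item
every row of $B$ has value $1$ at $c^*$ and value $\delta$ at all columns of
$A$.
\end{itemize}
Then there is a ladder of length $a+b+\delta$ whose rows are among those of $A$
and $B$ and whose columns are among $c^*$ and those of $A$ and $B$.
\end{lemma}

\begin{proof}
Write $A=(r_0,\dots,r_a;\,c_1,\dots,c_a)$ and
$B=(r'_0,\dots,r'_b;\,c'_1,\dots,c'_b)$. If $\delta=1$, take
\[
(r_0,\dots,r_a,r'_0,\dots,r'_b;\ c_1,\dots,c_a,c^*,c'_1,\dots,c'_b).
\]
If $\delta=0$, take
\[
(r'_0,\dots,r'_b,r_1,\dots,r_a;\ c'_1,\dots,c'_b,c_1,\dots,c_a).\qedhere
\]
\end{proof}

\subsection{Distributions and entropy}

A {\em distribution\/} is a probability distribution $\nu$ with finite support
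$\supp\nu$ on the set of rows. If $\nu(D)>0$, then $\nu|D$ denotes $\nu$
conditioned on $D$.

\begin{definition}
Let $\calP$ be a finite partition of the set of rows. Its {\em entropy\/} is
$H_\nu(\calP)=-\sum_{D\in\calP}\nu(D)\log\nu(D)$. A {\em random $\calP$-part\/}
of $\nu$ is the distribution $\nu|D$, where the class $D\in\calP$ is chosen with
probability $\nu(D)$.
\end{definition}

We use the bound $H_\nu(\calP)\le\log|\calP|$ and the chain rules for entropy
and mutual information \cite[Chapter 2]{CTh}. Let
$H_2(p)=-p\log p-(1-p)\log(1-p)$. Since
$H_2''(p)=-1/(p(1-p)\ln2)\le-4$ and $H_2(1/2)=1$, we have on $[0,1]$ that
\begin{gather}
H_2(p)\ge2\min\{p,1-p\},\label{eq:h1}\\
H_2(p)-2p(1-p)\ \text{ is concave.}\label{eq:h2}
\end{gather}

\subsection{Examples}

\begin{example}\label{ex:tree}
Let $h\ge1$. The rows of the relation $T_h$ are the binary words of length $h$,
its columns are the shorter words, and $x(\sigma)=1$ iff $\sigma1$ is a prefix of
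$x$. This is a tree with $2^h$ rows, so $\Ld(T_h)=h$. Every row has at most $h$
ones, and the rows $1^i0^{h-i}$ form a ladder with the columns $1^{j-1}$. Hence
$\Th(T_h)=h$. For any two columns, the sets of rows with value 1 are nested or
disjoint, so $\VC(T_h)=1$.
\end{example}

\begin{example}\label{ex:three}
The Littlestone dimension can exceed the threshold dimension. Take columns
$1,\dots,7$ and the following rows, each given by its set of ones:
\[
\begin{array}{llll}
r_{000}=\{7\},& r_{001}=\{4,7\},& r_{010}=\{2,7\},& r_{011}=\{2,3,5\},\\
r_{100}=\{1\},& r_{101}=\{1,6\},& r_{110}=\{1,3\},& r_{111}=\{1,3,7\}.
\end{array}
\]
They form a tree of height 3 whose columns, level by level, are $1$; $2,3$;
$4,5,6,7$. The column set of a ladder of length 3 would have to be $\{2,3,5\}$
or $\{1,3,7\}$. No row meets the first set in exactly two elements, and no row
misses the second. So there is no such ladder.

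Now take $m$ copies of this relation on disjoint sets of columns, and use all
unions of one row from each copy as rows. Stacking the trees gives a tree of
height $3m$, while a ladder has at most two columns in each copy. Therefore
$f(t)\ge3\lfloor t/2\rfloor$.
\end{example}

\section{Extracting a ladder from a tree}\label{s:main}

This section proves Theorem \ref{thm:main}. The main work is in Lemma
\ref{lem:key}. We prepare for it with two tools. The first makes a set of rows
almost homogeneous by fixing its values on a few columns. The second measures
how much of a tree survives this operation.

\subsection{Maximal sets of columns}\label{ss:max}

\begin{definition}
Let $\alpha$ be a distribution and $c$ a column. We write $\maj_\alpha(c)$ for
the more likely value of $r(c)$ when $r$ is drawn from $\alpha$, with ties
resolved in favor of 0. We write $\dev_\alpha(c)$ for the probability that
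$r(c)\ne\maj_\alpha(c)$.
\end{definition}

\begin{definition}
For a finite set $X$ of columns, $\calC(X)$ is the partition of the rows
according to their restrictions to $X$. Given a distribution $\nu$ and $\eps>0$,
we call $X$ {\em $\eps$-maximal for $\nu$\/} if
\[
H_\nu(\calC(X\cup\{c\}))\le H_\nu(\calC(X))+2\eps\quad\text{for every column $c$.}
\]
\end{definition}

The next two lemmas are the counterparts of the two properties of maximal sets
in \cite{PVV}: such sets have homogeneous classes, and they are cheap to find.

\begin{lemma}\label{lem:homog}
Let $X$ be $\eps$-maximal for $\nu$, and let $\alpha$ be a random
$\calC(X)$-part of $\nu$. Then $\E\dev_\alpha(c)\le\eps$ for every column $c$.
\end{lemma}

\begin{proof}
By the chain rule and \eqref{eq:h1},
\[
2\eps\ge H_\nu(\calC(X\cup\{c\}))-H_\nu(\calC(X))
=\E\,H_2(\dev_\alpha(c))\ge2\,\E\dev_\alpha(c).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:greedy}
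Let $\VC(M)\le v$. For every distribution $\nu$ and every $\eps>0$ there is an
$\eps$-maximal set $X$ with
\[
H_\nu(\calC(X))\le2v\log(1+v/\eps).
\]
\end{lemma}

\begin{proof}
Begin with the empty set, and keep adding a column that raises the entropy by
more than $2\eps$ while such a column exists. After $s\ge1$ steps, Proposition
\ref{prop:sauer} gives
\[
2\eps s\le H_\nu(\calC(X))\le v\log(s+1)\le2v\log(1+\sqrt s)\le2v\sqrt s.
\]
Hence $\sqrt s\le v/\eps$. The process therefore stops, and the final set is
$\eps$-maximal. The same chain of inequalities bounds its entropy.
\end{proof}

\subsection{Weights}\label{ss:weights}

Fix a tree of height $h\ge1$ in $M$. We call the words of length $h$ {\em
leaves\/} and the shorter words {\em nodes}, and we let $N$ be the set of nodes.
Until the end of the proof of Lemma \ref{lem:key}, we work with the relation
whose rows are the leaves, whose columns are the nodes, and whose entries are
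\[
x(\sigma)=r_x(c_\sigma).
\]
Its threshold dimension and VC dimension are at most those of $M$. We know the
entry $x(\sigma)$ only if $\sigma$ is a prefix of $x$, in which case it is the
bit of $x$ that follows $\sigma$.

\begin{definition}
For a distribution $\nu$ on the leaves and a word $\sigma$, let $\nu[\sigma]$ be
the probability that $\sigma$ is a prefix of a random leaf. The {\em weight\/}
of a node $\sigma$ is
\[
w_\nu(\sigma)=\frac{\nu[\sigma0]\,\nu[\sigma1]}{\nu[\sigma]},
\]
with $w_\nu(\sigma)=0$ if $\nu[\sigma]=0$. For $W\subseteq N$ we set
$w_\nu(W)=\sum_{\sigma\in W}w_\nu(\sigma)$.
\end{definition}

If $\nu$ is uniform, every level has weight $1/4$, so $w_\nu(N)=h/4$. The weight
is additive in $W$. The next lemma shows that conditioning the rows costs only
an additive term.

\begin{lemma}\label{lem:cond}
Let $\calP$ be a partition of the leaves and $\alpha$ a random $\calP$-part of
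$\nu$. Then, for every $W\subseteq N$,
\[
\E\,w_\alpha(W)\ge w_\nu(W)-\tfrac12H_\nu(\calP).
\]
\end{lemma}

\begin{proof}
Draw a leaf $x=x_1\ldots x_h$ from $\nu$ and let $D$ be its class, so that we may
take $\alpha=\nu|D$. Nodes with $\nu[\sigma]=0$ contribute to neither side.
Consider a node $\sigma$ of length $j$ with $\nu[\sigma]>0$. Let $\E_\sigma$
denote expectation conditioned on $x_1\ldots x_j=\sigma$. Put
$p=\nu[\sigma1]/\nu[\sigma]$ and $p_D=\alpha[\sigma1]/\alpha[\sigma]$, the latter
being defined whenever $x_1\ldots x_j=\sigma$. Then $\E_\sigma p_D=p$ and
\[
w_\nu(\sigma)=\nu[\sigma]\,p(1-p),\qquad
\E\,w_\alpha(\sigma)=\nu[\sigma]\,\E_\sigma\big[p_D(1-p_D)\big].
\]
By \eqref{eq:h2} and Jensen's inequality,
\begin{align*}
w_\nu(\sigma)-\E\,w_\alpha(\sigma)
&\le\tfrac12\,\nu[\sigma]\big(H_2(p)-\E_\sigma H_2(p_D)\big)\\
&=\tfrac12\,\nu[\sigma]\;I(x_{j+1};D\mid x_1\ldots x_j=\sigma),
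\end{align*}
where $I$ is mutual information. The right hand side is nonnegative, so its sum
over $W$ is at most its sum over all nodes. By the chain rule, the latter sum
equals
\[
\tfrac12\sum_{j=0}^{h-1}I(x_{j+1};D\mid x_1,\dots,x_j)
=\tfrac12I(x;D)=\tfrac12H_\nu(\calP).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:delete}
Let $K\ge1$, and let $\alpha$ be a distribution such that $w_\gamma(N)\le K$ for
every distribution $\gamma$ with $\supp\gamma\subseteq\supp\alpha$. If $D$ is a
set of leaves with $\alpha(D)\ge1-1/(2K)$, then
$w_{\alpha|D}(U)\ge w_\alpha(U)-1$ for every $U\subseteq N$.
\end{lemma}

\begin{proof}
We may assume that $\alpha(D)<1$. The partition into $D$ and its complement
$\overline D$ has entropy at most 1. By Lemma \ref{lem:cond},
\[
w_\alpha(U)-\tfrac12\le\alpha(D)\,w_{\alpha|D}(U)
+\alpha(\overline D)\,w_{\alpha|\overline D}(U)
\le w_{\alpha|D}(U)+\tfrac12.\qedhere
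\]
\end{proof}

\subsection{The construction of a ladder}

\begin{definition}
$\lambda(\nu,W)$ is the largest length of a ladder with all rows in $\supp\nu$
and all columns in $W$.
\end{definition}

\begin{lemma}\label{lem:key}
Suppose that $\Th(M)\le t$ and $\VC(M)\le v$, where $1\le v\le t$ are integers.
Let $L=36\,v\log(2t)$. Then
\begin{equation}\label{eq:key}
w_\nu(W)\le L\,\lambda(\nu,W)
\end{equation}
for every distribution $\nu$ on the leaves and every $W\subseteq N$.
\end{lemma}

\begin{proof}
We use induction on the size of $\supp\nu$, treating all sets $W$ at once. If the
support is a single leaf, all weights are 0. Assume that it has at least two
leaves, and write $w=w_\nu(W)$ and $\lambda=\lambda(\nu,W)$.

Let $\rho$ be the longest common prefix of the leaves in $\supp\nu$. For
$b\in\{0,1\}$, let $p_b=\nu[\rho b]>0$, let $\nu_b$ be $\nu$ conditioned on the
prefix $\rho b$, and let $w_b=w_{\nu_b}(W)$. Call a distribution {\em small\/} if
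its support is contained in $\supp\nu_0$ or in $\supp\nu_1$. The induction
hypothesis applies to all small distributions. Setting $K=Lt$, we obtain in
particular that
\begin{equation}\label{eq:K}
w_\gamma(N)\le K\quad\text{for every small $\gamma$.}
\end{equation}
Thus Lemma \ref{lem:delete} is applicable to every small distribution.

\begin{claim}\label{cl:root}
Either $w\le L\lambda$, or else $\rho\in W$ and $w_0+w_1\ge2w-1$.
\end{claim}

\begin{subproof}
If $w_b\ge w$ for some $b$, then $w\le L\lambda(\nu_b,W)\le L\lambda$ by the
induction hypothesis. Suppose that $w_0<w$ and $w_1<w$. For every node
$\sigma\ne\rho$ we have
$w_\nu(\sigma)=p_0w_{\nu_0}(\sigma)+p_1w_{\nu_1}(\sigma)$. Moreover,
$w_\nu(\rho)=p_0p_1$ and $w_{\nu_0}(\rho)=w_{\nu_1}(\rho)=0$. As $p_0+p_1=1$, the
positive number
\[
p_0(w-w_0)+p_1(w-w_1)
\]
equals $p_0p_1$ if $\rho\in W$ and $0$ otherwise. Hence $\rho\in W$. Each of the
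two summands is at most $p_0p_1$, so $w-w_0\le p_1$ and $w-w_1\le p_0$. Adding
these inequalities completes the proof.
\end{subproof}

For the rest of the proof we assume the second alternative. There are two
phases. In the first we pass to an almost homogeneous class on each side of
$\rho$. In the second we find a ladder in each of the two classes and join the
ladders.

\medskip
\centerline{\sc Phase 1}
\medskip

Let $\eps=1/(16tK^2)$. For $b=0,1$, choose an $\eps$-maximal set
$X_b\subseteq N$ for $\nu_b$ as in Lemma \ref{lem:greedy}. Since $v\le t$ and
$\log(2t)\le t$, we have $L\le36t^2$, and so
\[
1+v/\eps=1+16\,v\,t^3L^2\le1+16\cdot36^2\,t^8\le2^{15}t^8.
\]
Consequently,
\begin{equation}\label{eq:entropy}
H_{\nu_b}(\calC(X_b))\le30v+16v\log t\le L-6.
\end{equation}
Let $\alpha$ be a random $\calC(X_0)$-part of $\nu_0$, and let $\beta$ be a random
$\calC(X_1)$-part of $\nu_1$, chosen independently. Both are small. We measure
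how far each of them is from being constant on the nodes that matter to the
other by
\[
e_1=\sum_{\sigma\in N}w_\alpha(\sigma)\dev_\beta(\sigma),\qquad
e_2=\sum_{\sigma\in N}w_\beta(\sigma)\dev_\alpha(\sigma).
\]

\begin{claim}\label{cl:exp}
$\E\big[w_\alpha(W)+w_\beta(W)\big]\ge2w-L+5$ and $\E[e_1+e_2]\le1/(8tK)$.
\end{claim}

\begin{subproof}
By Lemma \ref{lem:cond} and \eqref{eq:entropy}, the first expectation is at least
$w_0+w_1-(L-6)$, and Claim \ref{cl:root} gives the stated bound. By independence,
Lemma \ref{lem:homog}, and \eqref{eq:K},
\[
\E\,e_1=\sum_{\sigma\in N}\E\,w_\alpha(\sigma)\cdot\E\dev_\beta(\sigma)
\le\eps\,\E\,w_\alpha(N)\le\eps K.
\]
The same bound holds for $e_2$, and $2\eps K=1/(8tK)$.
\end{subproof}

\medskip
\centerline{\sc Phase 2}
\medskip

Fix any outcome $(\alpha,\beta)$. For $\delta\in\{0,1\}$ define
\[
U_\delta=\{\sigma\in W:\maj_\beta(\sigma)=\delta\},\qquad
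V_\delta=\{\sigma\in W:\maj_\alpha(\sigma)=1-\delta\}.
\]

\begin{claim}\label{cl:two}
For each $\delta\in\{0,1\}$,
\[
L\lambda\ge\delta L+w_\alpha(U_\delta)+w_\beta(V_\delta)-4tK(e_1+e_2)-2.
\]
\end{claim}

\begin{subproof}
We first choose a ladder $A$ in $\supp\alpha$, using only rows and columns that
do little harm to the other side. Let
\[
U=\{\sigma\in U_\delta:\dev_\beta(\sigma)\le1/(2tK)\}.
\]
By the definition of $e_1$,
\begin{equation}\label{eq:U}
w_\alpha(U)\ge w_\alpha(U_\delta)-2tKe_1.
\end{equation}
For a leaf $x$, let
\[
g(x)=w_\beta\big(\{\sigma\in N:x(\sigma)\ne\maj_\alpha(\sigma)\}\big).
\]
The mean of $g$ under $\alpha$ is $e_2$. By Markov's inequality, the set
$D=\{x:g(x)\le2Ke_2\}$ satisfies $\alpha(D)\ge1-1/(2K)$. (If $e_2=0$, then
$\alpha(D)=1$.) Apply the induction hypothesis to $\alpha|D$ and $U$. With Lemma
\ref{lem:delete} and \eqref{eq:U}, it gives a ladder $A$ with rows in
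$D\cap\supp\alpha$ and columns in $U$ whose length $a$ satisfies
\begin{equation}\label{eq:a}
La\ge w_{\alpha|D}(U)\ge w_\alpha(U_\delta)-2tKe_1-1.
\end{equation}
Note that $a\le t$.

Next we choose a ladder $B$ in $\supp\beta$ that is compatible with $A$. Let $V$
consist of those $\sigma\in V_\delta$ at which all rows of $A$ have value
$1-\delta$. On $V_\delta$ this value is $\maj_\alpha(\sigma)$. The ladder $A$ has
$a+1\le2t$ rows, all in $D$, and therefore
\begin{equation}\label{eq:V}
w_\beta(V)\ge w_\beta(V_\delta)-4tKe_2.
\end{equation}
Let $D'$ be the set of leaves that have value $\delta$ at all columns of $A$.
These columns lie in $U$ and there are at most $t$ of them, so
$\beta(D')\ge1-1/(2K)$. Apply the induction hypothesis to $\beta|D'$ and $V$. With
Lemma \ref{lem:delete} and \eqref{eq:V}, it gives a ladder $B$ with rows in
$D'\cap\supp\beta$ and columns in $V$ whose length $b$ satisfies
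\begin{equation}\label{eq:b}
Lb\ge w_{\beta|D'}(V)\ge w_\beta(V_\delta)-4tKe_2-1.
\end{equation}

The rows of $A$ have value $1-\delta$ at the columns of $B$ by the choice of $V$.
The rows of $B$ have value $\delta$ at the columns of $A$ by the choice of $D'$.
The rows of $A$ begin with $\rho0$ and those of $B$ with $\rho1$, so their values
at $\rho$ are 0 and 1 respectively. Since $\rho\in W$, Lemma \ref{lem:join} with
$c^*=\rho$ yields $\lambda\ge a+b+\delta$. The claim now follows from
\eqref{eq:a} and \eqref{eq:b}.
\end{subproof}

Both $U_0,U_1$ and $V_0,V_1$ partition $W$. Adding the two inequalities of Claim
\ref{cl:two}, we obtain
\[
2L\lambda\ge L+w_\alpha(W)+w_\beta(W)-8tK(e_1+e_2)-4.
\]
This holds for every outcome $(\alpha,\beta)$, and the left hand side does not
depend on the outcome. Taking expectations and using Claim \ref{cl:exp}, we get
\[
2L\lambda\ge L+(2w-L+5)-1-4=2w,
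\]
which is \eqref{eq:key}.
\end{proof}

Theorem \ref{thm:main} is the case of the uniform distribution.

\begin{theorem}\label{thm:main1}
If $\Th(M)=t\ge1$ and $\VC(M)=v$, then $\Ld(M)\le144\,v\,t\log(2t)$.
\end{theorem}

\begin{proof}
The column of a ladder of length 1 is shattered, and a shattered set carries a
ladder. Hence $1\le v\le t$. Take any tree of height $h\ge1$ in $M$, and let $\nu$
be the uniform distribution on its leaves. By Lemma \ref{lem:key},
\[
h/4=w_\nu(N)\le L\,\lambda(\nu,N)\le36\,v\,t\log(2t).\qedhere
\]
\end{proof}

If $\Th(M)=0$, then every column is constant and $\Ld(M)=0$. Together with
$v\le t$, this gives the bound $f(t)\le144\,t^2\log(2t)$ stated in the
introduction.

\section{The dual dimension}\label{s:dual}

We prove Theorem \ref{thm:dual} in a form that keeps track of the VC dimension.

\begin{theorem}\label{thm:dual1}
If $\Ld(M)=d$ and $\VC(M)=v$, then
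\[
\Ld(M^\top)\le576\,(d+2)\,2^{d+v}\le576\,(d+2)\,4^d.
\]
For every $d$ there is a relation with $\Ld(M)=d$ and $\Ld(M^\top)=2^d$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:basic}, we have $\Th(M^\top)<2^{d+1}$,
$\VC(M^\top)<2^{v+1}$, and $v\le d$. If $\Th(M^\top)=0$, there is nothing to
prove. Otherwise Theorem \ref{thm:main1} gives
$\Ld(M^\top)\le144\cdot2^{v+1}\cdot2^{d+1}(d+2)$.

For the lower bound, let $M$ have $2^d$ rows and one column for each zero-one
vector of length $2^d$. Then $M$ has $d$ shattered columns, and it has too few
rows for a tree of height $d+1$. So $\Ld(M)=d$. The relation $M^\top$ has
$2^{2^d}$ rows and $2^d$ shattered columns, so $\Ld(M^\top)=2^d$.
\end{proof}

\begin{remark}
For every fixed $v\ge2$, the first bound is optimal up to a factor of $O(d)$
among relations of VC dimension at most $v$. Indeed, let $M=T_h^\top$, where $T_h$
is as in Example \ref{ex:tree}. The sets of ones of any two rows of $M$ are
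nested or disjoint, so $\VC(M)\le2$. Every column of $M$ has at most $h$ ones,
while the root column of a tree of height $d$ has at least $2^{d-1}$. Hence
$d=\Ld(M)$ satisfies $2^{d-1}\le h=\Ld(M^\top)$.
\end{remark}

\section{Homogeneous sets in stable graphs}\label{s:eh}

A set of vertices is {\em homogeneous\/} if it is a clique or an independent
set. We identify a graph with its adjacency matrix. The following lemma is
essentially known (cf.\ \cite{MSh}). We include a proof to make the dependence
on the dimension explicit.

\begin{lemma}\label{lem:eh}
A graph $G$ of order $n$ with $\Ld(G)=d$ has a homogeneous set with at least
$\frac12n^{1/(d+1)}$ vertices.
\end{lemma}

\begin{proof}
Call a sequence of distinct vertices {\em uniform\/} if each of its members is
adjacent either to all later members or to none. For a set $S$ of vertices, let
$\Ld(S)$ be the Littlestone dimension of the submatrix formed by the rows in $S$,
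with $\Ld(\emptyset)=-1$. We show by induction on $m$ that, if $\Ld(S)\le q$ and
$S$ contains no uniform sequence longer than $m$, then
\begin{equation}\label{eq:pascal}
|S|+1\le\sum_{i=0}^{q+1}\binom mi.
\end{equation}
This is clear if $S$ is empty. Otherwise $m\ge1$ and $q\ge0$. Choose $u\in S$ and
split $S\setminus\{u\}$ into the set $S_1$ of neighbors of $u$ and the set $S_0$
of non-neighbors. Neither set contains a uniform sequence longer than $m-1$. One
of them has dimension at most $q-1$, since otherwise $u$ would be the root of a
tree of height $q+1$ with rows in $S$. As $|S|+1=(|S_0|+1)+(|S_1|+1)$, the
induction hypothesis and Pascal's rule give \eqref{eq:pascal}.

Let $m$ be the length of a longest uniform sequence in $G$. By
\eqref{eq:pascal}, $n<(m+1)^{d+1}$. At least half of the first $m-1$ members of
the sequence are related to their successors in the same way. Together with the
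last member, they form a homogeneous set of size at least $(m+1)/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eh}]
Let $t=\Th(G)$, and take a ladder $r_0,\dots,r_t$, $c_1,\dots,c_t$ in $G$. A vertex
may occur in it both as a row and as a column. However, $r_i\ne c_i$ because
these two vertices are adjacent. Say that distinct indices $i,j\in\{1,\dots,t\}$
conflict if $r_i=c_j$ or $r_j=c_i$. Every index conflicts with at most two
others, so there is a set of at least $t/3$ indices without conflicts. The rows
and columns with these indices form a half graph. It follows that $t\le3(k-1)$.

By Theorem \ref{thm:main}, $\Ld(G)+1\le1296\,k^2\log(6k)$, and Lemma \ref{lem:eh}
completes the proof.
\end{proof}

\begin{remark}\label{rem:random}
If a bound of the form $\frac12n^c$ is to hold for all $n$, then $c$ cannot exceed
$O(\log k/k)$. Let $k\ge3$ and $n=\lfloor2^{(k-1)/2}\rfloor$. In a random graph of
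order $n$, the expected number of half graphs of order $k$ is at most
$n^{2k}2^{-k^2}\le2^{-k}$. The expected number of homogeneous sets of size $k$ is
at most $2/k!$. So some graph of order $n$ has neither.
\end{remark}

\section{Open questions}\label{s:open}

\que
By Example \ref{ex:three} and Theorem \ref{thm:main},
\[
3\lfloor t/2\rfloor\le f(t)\le144\,t^2\log(2t).
\]
Is $f$ linear? Our proof pays $O(v\log t)$ levels at every step of the ladder,
and we have no example in which this price is unavoidable.

\que
Can the factor $\log(2t)$ in Theorem \ref{thm:main} be removed for relations of
bounded VC dimension?

\que
Theorem \ref{thm:dual} leaves the base of the exponential between 2 and 4. A
bound $f(t)\le t^{1+o(1)}$ would show that it is 2. What is its value?

\que
Determine the best exponent in Theorem \ref{thm:eh}. By Remark
\ref{rem:random}, it lies between $\Omega(1/(k^2\log k))$ and $O(\log k/k)$.

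\que
The last step of Lemma \ref{lem:key} uses the fact that the two ways of joining
ladders account for both possible entries. Is there a polynomial bound for
matrices with more than two distinct entries, or for real-valued matrices with a
margin?

\end{document}
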